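# Sharp energy bounds for subsets of subvarieties of algebraic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite subset of a $d$-dimensional subvariety $V$ of an algebraic group. Suppose that every coset of a connected subgroup lying in $V$ contains at most $\tau$ points of $A$. We prove that the multiplicative energy satisfies $E(A)\ll |A|^3(\tau/|A|)^{1/d}$, over any field. This replaces the exponentially small exponent in a theorem of Shkredov by one that is optimal in every positive characteristic. Over $\mathbb C$, for $d\ge2$, we improve $1/d$ to the optimal value $2/d$, up to a factor $|A|^\varepsilon$. As an application, we determine the exact range of $L^r\to L^4$ Fourier extension estimates for hypersurfaces of bounded degree over finite fields whose characteristic exceeds the degree.

## 1. Introduction

Let $G$ be an algebraic group over an algebraically closed field $K$, embedded as a locally closed subset of $\mathbb P^n$. It need not be commutative, connected or linear. For finite $A,B\subset G$ put
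$$E(A,B)=|\{(a,a',b,b')\in A^2\times B^2: ba^{-1}=b'a'^{-1}\}|,\qquad E(A)=E(A,A).$$

A *subvariety* is a Zariski closed subset of $G$. Its degree is the sum of the degrees of its irreducible components. Throughout, $V$ is a subvariety of dimension at most $d$, where $d\ge1$, and $\Delta$ is a number such that
$$\deg(xV^{\pm1}y)\le\Delta\qquad\text{for all }x,y\in G .$$
One can choose $\Delta$ in terms of $\deg V$, $n$, and the degrees of the polynomials defining $G$ and its operations. For $G=K^n$ one can take $\Delta=\deg V$.

A *flat* is a coset of a connected closed subgroup; in particular, points are flats. For finite $A\subset V$ put
$$\tau(A)=\max\{|A\cap F| : F\text{ is a flat contained in }V\}.$$

### Previous results

Suppose that $G$ and $V$ are defined over $\mathbb F_q$. Let $t=t(V)$ be the largest size of a coset of an algebraic subgroup contained in $V(\mathbb F_q)$. Shkredov [Sh] proved that if $q$ is large, $A\subset V(\mathbb F_q)$ and $|A|\ge t^{1+\varepsilon}$, then $E(A)\ll|A|^{3-\delta}$ for some $\delta=\delta(\varepsilon,d)>0$. For commutative $G$ his argument gives
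$$E(A)\ll |A|^3(t/|A|)^{\beta},\qquad \beta=(2^{d+1}-d-2)^{-1}.\tag{1}$$
(The arXiv version prints $2^{d+1}-d-5$ for $d\ge 2$. The Gowers norm inequality used there gives the value in (1), and the example in Section 4 rules out the printed value for $d=2$.) For noncommutative $G$ there is a further loss from the Balog–Szemerédi–Gowers theorem. Shkredov himself contrasts the exponential dependence on $d$ with the natural scale $1/d$.

I know of no later improvement in this generality. The incidence bounds of Milojević, Sudakov and Tomon [MST] hold over any field, but they assume that there are no large complete bipartite subgraphs. That assumption fails here, because a variety with no flats of positive dimension can contain a product of two curves. Stronger bounds are known for particular quadrics; see [IKLPS, PX, Le].

More is known in the additive group $\mathbb R^n$. Jing and Wu [JW] proved $E(A)\ll\tau(A)|A|^{2+\varepsilon}$ for irreducible nonplanar surfaces in $\mathbb R^3$. Hu [Hu] extended their method to real varieties of any dimension. For hypersurfaces of dimension $d\ge2$ his bound is $\Lambda^{2/d}|A|^{3-2/d+\varepsilon}$, and the exponent of $|A|$ can be smaller in higher codimension. His parameter $\Lambda$ measures concentration on flats and on certain other subvarieties.

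### New results

**Theorem 1 (any field).** For every nonempty finite $A\subset V$,
$$E(A)\le 12\,\Delta^{1+1/d}\,|A|^{3}\left(\frac{\tau(A)}{|A|}\right)^{1/d}.\tag{2}$$
More generally, let $A,B\subset V$ be finite and nonempty, and let $0\le k<d$ be an integer. Suppose that $T\ge\tau(B)$, and that $|A\cap W|\le T\deg W$ for every irreducible subvariety $W\subset V$ with $\dim W\le k$. Then
$$E(A,B)\le 12\,\Delta\,|A|^2|B|\left(\frac{\Delta T}{|A|}\right)^{1/(d-k)}.\tag{3}$$

**Corollary 2.** Let $G$ and $V$ be defined over any finite field $\mathbb F_q$. For every nonempty $A\subset V(\mathbb F_q)$ and every integer $0\le k<d$,
$$E(A)\le12\,\Delta\,|A|^3\left(\frac{2\Delta\max(t,q^k)}{|A|}\right)^{1/(d-k)}.$$

Thus (1) holds in every algebraic group with $\beta=1/d$, and with $\beta=1/(d-k)$ when $t\asymp q^k$. In Shkredov's main theorem one can therefore take
$$\delta=\frac{\varepsilon}{(1+\varepsilon)d}.$$
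The exponents $1/d$ and $1/(d-k)$ are optimal for all $d$ and $k$, in every positive characteristic (Section 4).

Over $\mathbb C$ the exponent doubles.

**Theorem 3.** Let $K=\mathbb C$, $d\ge2$ and $\varepsilon>0$. Every finite $A\subset V$ satisfies
$$E(A)\ll_{G,d,\deg V,\varepsilon}\ \tau(A)^{2/d}\,|A|^{3-2/d+\varepsilon}.$$

The exponent $3-2/d$ is optimal for every $d\ge2$. For real points in an additive group, Theorem 3 is essentially contained in the method of [JW, Hu]. What is new is that it holds for complex points and in all algebraic groups, including tori, abelian varieties and $\mathrm{GL}_n$.

For the application, let $S\subset\mathbb F_q^{d+1}$ carry the uniform probability measure $\sigma$. Fix a nontrivial additive character $\chi$ and put
$$(f\,d\sigma)^\vee(x)=|S|^{-1}\sum_{\xi\in S}f(\xi)\chi(x\cdot\xi).$$
Let $R^*(r\to4)$ be the best constant in $\|(f\,d\sigma)^\vee\|_{\ell^4}\le R^*(r\to4)\|f\|_{L^r(\sigma)}$.

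**Theorem 4.** Let $S\subset\mathbb F_q^{d+1}$ be the zero set of a nonzero polynomial of degree at most $\Delta$, where $\Delta<\operatorname{char}\mathbb F_q$. Assume $|S|\ge cq^d$ with $c>0$. Let $k$ be the largest dimension of an affine subspace contained in $S$, assume $k<d$, and put
$$r_0=\frac{4(d-k)}{3(d-k)-1}.$$
Then $R^*(r\to4)\ll1$ for $r\ge r_0$, while $R^*(r\to4)\gg q^{(d-k)(1/r-1/r_0)}$ for $1\le r<r_0$. The constants depend only on $d,\Delta,c$.

In other words, the necessary condition of Mockenhaupt and Tao [MT] is sufficient at $L^4$ for all these hypersurfaces, including the endpoint. This was known in special cases, such as plane curves [KS], paraboloids (see [MT, LL]) and spheres [IKLPS, PX]. The last case for spheres, a conjecture of Koh, Pham and Vinh, was settled recently by Pham and Xue [PX]. Theorem 4 assumes neither smoothness nor Fourier decay.

## 2. Preliminaries

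Put
$$\ell_{A,B}(g)=|\{a\in A:ga\in B\}|,\qquad \rho_A(g)=|\{a\in A:ag\in A\}|.$$
The equation $ba^{-1}=b'a'^{-1}$ is equivalent to $a^{-1}a'=b^{-1}b'$. Hence
$$E(A,B)=\sum_g\ell_{A,B}(g)^2=\sum_g\rho_A(g)\rho_B(g).\tag{4}$$
In particular, $E(A^{-1})=E(A)$ and $E(A,B)^2\le E(A)E(B)$. If $A=\bigsqcup A_i$, then $\ell_{A,A}=\sum_{i,j}\ell_{A_i,A_j}$, so the triangle inequality in $\ell^2$ gives
$$E(A)^{1/4}\le\sum_iE(A_i)^{1/4}.\tag{5}$$

We use Bézout's inequality $\deg(X\cap Y)\le\deg X\deg Y$ [Fu, §12.3]. We also use the standard estimate
$$|W\cap\mathbb P^n(\mathbb F_q)|\le 2\deg W\cdot q^{\dim W},\tag{6}$$
which holds whether or not $W$ is defined over $\mathbb F_q$ [LR].

## 3. Proof of Theorem 1

Let $W$ be an irreducible subvariety. A *proper section* of $W$ is either the empty set or a set $W\cap xV^{\pm1}y$ different from $W$. Its components have dimension less than $\dim W$ and total degree at most $\Delta\deg W$.

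We will count solutions of $sa=b$ with $a\in W$ and $b\in V$. If $sW\not\subset V$, then $a$ lies in a proper section determined by $s$. The difficulty is that $V$ may contain many translates of $W$. The next lemma deals with this by also allowing sections determined by $b$.

**Lemma 5.** There are proper sections $Y_s$ ($s\in G$) and $Z_b$ ($b\in V$) of $W$ with the following property. Whenever $a\in W$, $s\in G$ and $b=sa\in V$, at least one of the following holds:

1. $a\in Y_s$;
2. $a\in Z_b$;
3. $sW$ lies in a flat contained in $V$.

*Proof.* Put $U=W^{-1}W$ and $U^0=\{1\}$. The closures of the product sets $U^j$ are irreducible and increasing, so they stabilize at an irreducible closed set $H$. This set is the closure of the group $\bigcup_jU^j$. Hence $H$ is a connected closed subgroup.

Given $s$, let $j\ge0$ be least such that $sWU^j\not\subset V$. Choose $y\in U^j$ with $sWy\not\subset V$, and put
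$$Y_s=\{w\in W:swy\in V\}=W\cap s^{-1}Vy^{-1}.$$

Given $b$, let $j\ge0$ be least such that $bU^{j+1}\not\subset V$. Choose $z\in WU^j$ with $bW^{-1}z\not\subset V$, and put
$$Z_b=\{w\in W:bw^{-1}z\in V\}=W\cap zV^{-1}b.$$
In either definition, take the empty set if there is no such $j$.

Now let $b=sa\in V$ with $a\in W$. Since $b\in sW$ and $s\in bW^{-1}$, we have a chain
$$\{b\}\subset sW\subset bU\subset sWU\subset bU^2\subset sWU^2\subset\cdots.$$
If every term lies in $V$, then $sW\subset bH\subset V$, which is alternative 3. Otherwise consider the first term that does not lie in $V$.

Suppose this term is $sWU^j$. Then $j$ is the index used to define $Y_s$, and $say=by\in bU^j\subset V$. So $a\in Y_s$.

Suppose it is $bU^{j+1}$. Then $j$ is the index used to define $Z_b$, and $ba^{-1}z=sz\in sWU^j\subset V$. So $a\in Z_b$. ∎

Now assume the hypotheses of (3), and define $L$ by
$$|A|=\Delta TL^{d-k}.$$
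We must show $E(A,B)\le12\Delta|A|^2|B|/L$. Since $E(A,B)\le|A|^2|B|$, we may assume $L\ge1$.

**Lemma 6.** There are a partition $A=\bigsqcup_{i\in I}A_i$ and irreducible subvarieties $W_i$ with $A_i\subset W_i\subset V$ such that
$$|I|\le\frac{2|A|}{TL},\qquad\sum_{i\in I}m_i\le\frac{2\Delta|A|}{L}.$$
Here $m_i$ is the maximum of $|A_i\cap Y|$ over the proper sections $Y$ of $W_i$.

*Proof.* For irreducible $W\subset V$ put
$$\omega(W)=T\deg W\cdot L^{\max(\dim W-k,\,0)}.$$
Start with $R=A$. As long as some irreducible $W\subset V$ satisfies $|R\cap W|>\omega(W)$, choose such a $W$ of least dimension. Record the piece $(A_i,W_i)=(R\cap W,W)$ and remove $A_i$ from $R$.

The hypothesis on $A$ forces $\dim W_i>k$, so $|A_i|>TL$. Hence this process produces at most $|A|/(TL)$ pieces.

Let $Y$ be a proper section of such a $W_i$. By the minimality of $\dim W_i$, each component $Y'$ of $Y$ satisfies
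$$|A_i\cap Y'|\le\omega(Y')\le T\deg Y'\cdot L^{\dim W_i-k-1}.$$
Summing over components gives $m_i\le\Delta\,\omega(W_i)/L\le\Delta|A_i|/L$. So these pieces contribute at most $\Delta|A|/L$ to $\sum m_i$.

When the process stops, $|R\cap W|\le\omega(W)$ for every irreducible $W\subset V$. Distribute the remaining points among the irreducible components of $V$, and use these components as the remaining $W_i$. This adds at most $\Delta\le|A|/(TL)$ pieces. For each of them,
$$m_i\le\Delta\deg W_i\cdot TL^{d-k-1}=\deg W_i\cdot|A|/L.$$
So they also contribute at most $\Delta|A|/L$ in total. ∎

*Proof of Theorem 1.* Put $\lambda=\Delta|A|/L$ and $\ell=\ell_{A,B}$. Let
$$S=\{s:\ell(s)>8\lambda\},\qquad M=\sum_{s\in S}\ell(s).$$
Thus $M$ counts the triples $(s,a,b)\in S\times A\times B$ with $sa=b$, and $M\ge 8\lambda|S|$.

Consider the triples with $a\in A_i$, and apply Lemma 5 to $W_i$. Alternative 1 accounts for at most $m_i$ triples for each $s$. Alternative 2 accounts for at most $m_i$ triples for each $b$. Alternative 3 accounts for at most $\tau(B)\le T$ triples for each $s$. By Lemma 6,
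$$M\le(|S|+|B|)\sum_im_i+T|I||S|\le4\lambda|S|+2\lambda|B|\le\frac M2+2\lambda|B|.$$
Hence $M\le4\lambda|B|$. Since $\ell\le|A|$ and $\sum_s\ell(s)=|A||B|$,
$$E(A,B)=\sum_s\ell(s)^2\le8\lambda|A||B|+|A|M\le12\lambda|A||B|.$$
This proves (3). For (2), take $B=A$, $k=0$ and $T=\tau(A)\ge1$. ∎

*Proof of Corollary 2.* Suppose a flat in $V$ meets $A$, and write it as $aH$ with $a\in A$. Let $H'$ be the intersection of the Frobenius conjugates of $H$. This is an algebraic subgroup defined over $\mathbb F_q$, and $A\cap aH\subset aH'(\mathbb F_q)\subset V(\mathbb F_q)$. Hence $\tau(A)\le t$. By (6), we may apply (3) with $B=A$ and $T=2\max(t,q^k)$. ∎

## 4. Sharpness

**Characteristic $p>0$.** Let $0\le k<d$ and $h=d-k$. Choose distinct integers $e_1,\dots,e_h\in[2,2h+1]$ prime to $p$. Put
$$V_0=\{(x,y)\in K^h\times K:y=x_1^{e_1}+\dots+x_h^{e_h}\},\qquad V=V_0\times K^k\subset K^{d+1}.$$

We claim that $V_0$ contains no flat of positive dimension. A nontrivial connected closed subgroup of $K^{h+1}$ contains a copy of $\mathbb G_a$. So such a flat would give an identity
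$$y+\phi_0(z)=\sum_{i=1}^h(x_i+\phi_i(z))^{e_i},$$
where the $\phi_i$ are additive polynomials and $\phi_1,\dots,\phi_h$ are not all zero. The nonconstant summands on the right have degrees of the form $e_ip^{a_i}$. These are distinct, and none is a power of $p$. The left side is constant or has degree a power of $p$, a contradiction.

Hence $\tau(V(\mathbb F_q))=q^k$. Applying (2) to a finite coset in $V(\mathbb F_q)$, whose energy is the cube of its size, shows that $t(V)\asymp_d q^k$ as well.

For a subfield $\mathbb F_{q_0}\subset\mathbb F_q$, take $A=V_0(\mathbb F_{q_0})\times\mathbb F_q^k$. Then $|A|=q_0^hq^k$, and $A$ lies in a group of order $q_0|A|$. By Cauchy–Schwarz,
$$E(A)\ge\frac{|A|^3}{q_0}=|A|^3\left(\frac{q^k}{|A|}\right)^{1/(d-k)}.$$
So the exponents in Theorem 1 and Corollary 2 cannot be increased.

**Characteristic zero.** Let $V=\{(x,\sum x_i^2):x\in\mathbb C^d\}$, and let $A$ consist of the points with $x\in\{1,\dots,L\}^d$. The line through two distinct real points of $V$ is not contained in $V$, so $\tau(A)=1$. Also $|A-A|\ll_d L^{d+2}$. Hence $E(A)\gg_d|A|^{3-2/d}$, and the exponent in Theorem 3 is optimal.

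## 5. Proof of Theorem 4

Let $P$ be the defining polynomial, let $V$ be its zero set over $\overline{\mathbb F}_q$, and let $p$ be the characteristic. Put $\delta=1/(d-k)$, so that $4/r_0=3-\delta$.

We first note that
$$\text{if }\Gamma\text{ is an additive subgroup and }x+\Gamma\subset S,\text{ then }|\Gamma|\le q^k.\tag{7}$$
Indeed, choose a basis $\gamma_1,\dots,\gamma_j\in\Gamma$ of the $\mathbb F_q$-span of $\Gamma$. The polynomial $P(x+\sum z_i\gamma_i)$ has degree less than $p$ and vanishes on $\mathbb F_p^j$. It is therefore zero, and so $j\le k$.

In particular, $\tau(S)\le q^k$. By (3) and (6),
$$E(A,B)\ll q^{k\delta}|A|^{2-\delta}|B|\qquad(A,B\subset S).\tag{8}$$

Below, $\|\cdot\|_r$ and convolution refer to counting measure. Orthogonality of characters gives
$$\|(f\,d\sigma)^\vee\|_4^4=q^{d+1}|S|^{-4}\|f*f\|_2^2.\tag{9}$$
We have $|S|\asymp q^d$. Taking $f$ to be the indicator function of a $k$-dimensional affine subspace of $S$ gives
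$$R^*(r\to4)^4\gg q^{1-3(d-k)+4(d-k)/r},$$
which is the stated lower bound.

For the upper bound it suffices to treat $r=r_0$. By (9) and the identity $d+1+k\delta=d(1+\delta)$, it is enough to prove
$$\|f*f\|_2^2\ll q^{k\delta}\|f\|_r^4\tag{10}$$
for $f\ge0$ supported on $S$.

**Case $\delta<1$.** We use a bilinear dyadic summation, as in [LL, PX]. Order the points of $S$ by decreasing value of $f$. Let $A_j$ consist of the points in positions $2^j,\dots,2^{j+1}-1$, and put $x_j=2^{j/r}\max_{A_j}f$. Then
$$f\le\sum_j2^{-j/r}x_j1_{A_j},\qquad\sum_jx_j^r\le2\|f\|_r^r.$$
For $i\le j$, estimate (8) gives
$$\|1_{A_i}*1_{A_j}\|_2\ll q^{k\delta/2}\,2^{i(1-\delta/2)+j/2}=q^{k\delta/2}\,2^{(i+j)/r}\,2^{-(j-i)(1-\delta)/4}.$$
Since $r\le2$, it follows that
$$\|f*f\|_2\ll q^{k\delta/2}\sum_{i,j}x_ix_j2^{-|i-j|(1-\delta)/4}\ll q^{k\delta/2}\sum_jx_j^2\ll q^{k\delta/2}\|f\|_r^2.$$

**Case $\delta=1$.** Here $k=d-1$ and $r=2$. We have $\|f*f\|_2^2=\sum_sF(s)^2$, where $F(s)=\sum_xf(x)f(x+s)$.

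Call $s\in\mathbb F_q^{d+1}$ exceptional if $W+s=W'$ for some irreducible components $W,W'$ of $V$ that meet $S$. For fixed $W,W'$, these $s$ lie in one coset of the stabilizer of $W$ in $\mathbb F_q^{d+1}$. By (7) there are $O(q^k)$ exceptional $s$, and each has $F(s)\le\|f\|_2^2$.

For every other $s$, Bézout's inequality and (6) give $|S\cap(S-s)|\ll q^k$. Hence $F(s)^2\ll q^k\sum_xf(x)^2f(x+s)^2$. Summing over $s$ proves (10). ∎

## 6. Proof of Theorem 3

We use real polynomial partitioning with two applications of Cauchy–Schwarz, following Jing and Wu [JW] and Hu [Hu]. The new difficulty is that the partition walls are arbitrary real subvarieties of $V$. Their dimension $m$ may exceed $d$, and on such a wall the real argument saves only $2/m$.

We recover the loss by studying complex tangent spaces. Either translates of a wall meet it in real codimension two, or there is a subgroup by which we can take a quotient. Complex tangent spaces of walls were used for point–curve incidences by Sheffer, Szabó and Zahl [SSZ].

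### 6.1. Tools

The standard affine charts of $\mathbb P^n(\mathbb C)$ make $G$ a semialgebraic group. Dimensions of semialgebraic sets are real dimensions. Call a set or map *tame* if it is semialgebraic with complexity bounded in terms of the fixed parameters.

We use the following standard facts, together with the formula for the dimension of a semialgebraic set in terms of the fibres of a map. See [BCR, vdD] for (S1) and (S2).

**(S1)** Sets defined from tame sets by first-order formulas of bounded length are tame. A tame set is a disjoint union of $O(1)$ connected tame real-analytic submanifolds. A tame equivalence relation has a tame set of representatives. A tame set of dimension $u\ge1$ admits a tame injection, not necessarily continuous, into $\mathbb R^u$.

**(S2)** The Zariski closure in $\mathbb C^l$ of a tame set $Y\subset\mathbb R^l$ has bounded degree and complex dimension $\dim Y$. Applying the linear map $(x,y)\mapsto x+iy$ in charts shows that the Zariski closure in $G$ of a tame subset of $G$ is tame.

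**(S3)** [GK, Theorem 4.1] Given $N$ points of $\mathbb R^u$ and $D\ge1$, there is a nonzero polynomial $f$ of degree at most $D$ such that each component of $\mathbb R^u\setminus Z(f)$ contains $O_u(N/D^u)$ of the points. Repeated points are allowed: the proof by the polynomial ham sandwich theorem is the same with multiplicities.

**(S4)** If $Y\subset\mathbb R^l$ is tame of dimension at most $j$ and $\deg f\le D$, then $Y$ meets $O(D^j)$ components of $\mathbb R^l\setminus Z(f)$. This follows from (S2) and [ST, Theorem A.2].

### 6.2. The induction

Fix $\tau\ge1$, and call a finite set $A\subset V$ *admissible* if $\tau(A)\le\tau$. Put
$$\alpha=3-\frac2d+\varepsilon>2,\qquad\Phi(A)=\tau^{2/d}|A|^\alpha.$$
If $|A|\ll\tau$, then trivially $E(A)\le|A|^3\ll\Phi(A)$.

We prove the following statement by induction on $m$. Theorem 3 is the case $W=V$.

> If $W\subset V$ is semialgebraic of dimension at most $m$, then $E(A)\ll\Phi(A)$ for all admissible $A\subset W$. The constant depends only on $G,d,\varepsilon$ and the complexity of $W$.

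The case $m=0$ is trivial, so let $m\ge1$. By (5) and induction, we may split $W$ into $O(1)$ tame parts and discard those of dimension less than $m$. So we may assume that $W$ is a connected real-analytic submanifold of dimension $m$.

For $a\in W$, define real subspaces of the complex Lie algebra of $G$ by
$$P_a=a^{-1}T_aW,\qquad Q_a=(T_aW)a^{-1}=\operatorname{Ad}(a)P_a.$$
For a real subspace $R$, write $R^+=R+iR$ and $R^-=R\cap iR$. Then
$$\dim_{\mathbb C}R^++\dim_{\mathbb C}R^-=\dim_{\mathbb R}R.\tag{11}$$
After a further splitting, we may assume that $e=\dim_{\mathbb C}P_a^+$ is constant on $W$. Then $P^+,P^-,Q^+,Q^-$ are tame real-analytic maps from $W$ to Grassmannians. Inverting $V$, $W$ and $A$ preserves the problem and interchanges $P$ and $Q$.

Let $X\subset V$ be the Zariski closure of $W$ in $G$. Some $a\in W$ is a smooth point of $X$, and there $T_aW+iT_aW\subset T_aX$. Hence
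$$e\le d,\qquad e\le m\le2e.\tag{12}$$

**Lemma 7.** If $\xi\in P_a^+$ for all $a\in W$, then $X\exp(z\xi)=X$ for all $z\in\mathbb C$.

*Proof.* Regard $\xi$ as a left-invariant algebraic vector field. Let $f$ be a regular function on a Zariski open set $\Omega\subset G$ that vanishes on $X\cap\Omega$. At $a\in W\cap\Omega$, the differential of $f$ is complex linear and vanishes on $T_aW$. Hence $(\xi f)(a)=0$. By Zariski density, $\xi f$ vanishes on $X\cap\Omega$.

By iteration, every $\xi^jf$ vanishes there. Taylor's formula now gives $x\exp(z\xi)\in X$ for each $x\in X$ and small $z$. Analytic continuation extends this to all $z$. Replacing $z$ by $-z$ gives equality. ∎

Let $\Sigma=\{g:Xg=X\}$, and let $\Sigma^\circ$ be its identity component. Suppose $P^+$ is constant. By Lemma 7, every $P_a$ lies in the Lie algebra of $\Sigma$, so the map $W\to G/\Sigma^\circ$ has zero differential. Thus $W$ lies in one flat $a\Sigma^\circ\subset X$. Then $|A|\le\tau$ and we are done. The case of constant $Q^+$ is symmetric.

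From now on we assume that **$P^+$ and $Q^+$ are nonconstant**.

### 6.3. Exceptional pairs

Let $\mathcal R\subset W\times W$ be the union of the following equivalence relations on pairs $(a,b)$:

- $a^{-1}X=b^{-1}X$;
- $Xa^{-1}=Xb^{-1}$;
- $\gamma(a)=\gamma(b)$, for each *nonconstant* map $\gamma$ among $P^+,P^-,Q^+,Q^-$.

**Lemma 8.** For admissible $A\subset W$,
$$\sum_g|\{a:(a,ga)\in\mathcal R\cap (A\times A)\}|^2\ll\Phi(A).$$
The same holds with $ag$ in place of $ga$.

*Proof.* It suffices to treat one of the at most six equivalence relations. We claim that each of its classes $F$ satisfies $E(A\cap F)\ll\Phi(A\cap F)$.

For the first two relations, $F$ lies in an orbit in $X$ of the left or right stabilizer of $X$. These stabilizers are tame, so they have $O(1)$ components. Thus $F$ is covered by $O(1)$ flats contained in $V$, and $|A\cap F|\ll\tau$.

For the other relations, $F$ is a fibre of a nonconstant tame analytic map on a connected manifold. So $F$ is tame of dimension less than $m$, and the induction hypothesis applies.

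Since $\alpha\ge2$, the claim gives
$$\Big\|\sum_F\ell_{A\cap F,A\cap F}\Big\|_2\le\sum_FE(A\cap F)^{1/2}\ll\tau^{1/d}\sum_F|A\cap F|^{\alpha/2}\le\Phi(A)^{1/2}.$$
The same calculation applies to $\sum_F\rho_{A\cap F}$. ∎

The remaining pairs are described by the tame sets
$$Y_g=\{a\in W:ga\in W,\ (a,ga)\notin\mathcal R\},\qquad Y'_g=\{a\in W:ag\in W,\ (a,ag)\notin\mathcal R\}.$$

**Lemma 9.**

(a) If $Y_g\ne\emptyset$, then the set $W\cap g^{-1}X$, which contains $Y_g$, has dimension at most $m-1$. The same holds for $Y'_g$ and $W\cap Xg^{-1}$.

(b) If $P^-$ is nonconstant, then $\dim Y_g\le m-2$. If $Q^-$ is nonconstant, then $\dim Y'_g\le m-2$.

*Proof.* By symmetry it suffices to treat $Y_g$.

(a) If $W\cap g^{-1}X$ has dimension $m$, then $W\subset g^{-1}X$ by analytic continuation. Hence $gX\subset X$, and so $gX=X$. Every pair $(a,ga)\in W\times W$ then belongs to $\mathcal R$, so $Y_g$ is empty.

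(b) Suppose that $Y_g$ contains a submanifold $Y$ of dimension $m-1$. Take $a\in Y$, and put $b=ga$ and $R=a^{-1}T_aY$. Both $Y$ and $gY$ lie in $W$, so $R\subset P_a\cap P_b$.

If $\dim_{\mathbb C}R^+=e$, then $P_a^+=R^+=P_b^+$. Otherwise (11) gives $\dim_{\mathbb C}R^-\ge m-e$, and so $P_a^-=R^-=P_b^-$. Both $P^+$ and $P^-$ are nonconstant, so in either case $(a,b)\in\mathcal R$. This contradicts $a\in Y_g$. ∎

### 6.4. Partitioning

**Lemma 10.** Let $W'\subset W$ be tame with $\dim(W\setminus W')<m$. Let $u\ge1$, and let $\psi:W'\to\mathbb R^u$ be a tame map whose nonempty fibres have dimension $m-u$. Suppose there are integers $0\le c,c'\le u$ with
$$c+c'\ge 2u/d$$
such that, for all $g\in G$,
$$\dim\{(\psi(a),\psi(ga)):a\in Y_g\cap W'\cap g^{-1}W'\}\le u-c,\qquad\dim\psi(Y'_g\cap W')\le u-c'.$$
Then $E(A)\ll\Phi(A)$ for all admissible $A\subset W$.

*Proof.* By (5) and the induction on $m$, we may assume $A\subset W'$. Let $D$ be a large constant to be chosen. Implied constants are independent of $D$ unless indicated.

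Apply (S3) to the points $\psi(a)$, $a\in A$, and let $f$ be the resulting polynomial. Put $A_0=A\cap\psi^{-1}(Z(f))$. The components of $\mathbb R^u\setminus Z(f)$, which we call cells, split $A'=A\setminus A_0$ into sets $A_i$ ($i\ge1$) with $|A_i|\ll|A|/D^u$.

The set $\psi^{-1}(Z(f))$ has dimension less than $m$ and complexity $O_D(1)$. Hence $E(A_0)\ll_D\Phi(A)$.

Fix $g$ and apply (S4) to the polynomial $f(x)f(y)$ on $\mathbb R^{2u}$. It shows that the pairs $(a,ga)\in(A'\times A')\setminus\mathcal R$ lie in $O(D^{u-c})$ of the products $A_i\times A_j$. Cauchy–Schwarz, Lemma 8 and (4) give
$$E(A')\ll\Phi(A)+D^{u-c}\sum_{i,j\ge1}E(A_i,A_j)=\Phi(A)+D^{u-c}\sum_g\Big(\sum_{i\ge1}\rho_{A_i}(g)\Big)^2.$$
Similarly, $\psi(Y'_g\cap W')$ meets $O(D^{u-c'})$ cells. A second application of Cauchy–Schwarz and Lemma 8 gives
$$\sum_g\Big(\sum_{i\ge1}\rho_{A_i}(g)\Big)^2\ll\Phi(A)+D^{u-c'}\sum_{i\ge1}E(A_i).$$
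Combining these bounds with (5), we obtain
$$E(A)\le C_D\Phi(A)+CD^{2u-c-c'}\sum_{i\ge1}E(A_i).\tag{13}$$

Now $\sum_{i\ge1}\Phi(A_i)\ll D^{-u(\alpha-1)}\Phi(A)$, and
$$2u-c-c'-u(\alpha-1)=\frac{2u}d-c-c'-u\varepsilon\le-\varepsilon.$$
So we can fix $D$, independently of $A$, such that $|A_i|\le|A|/2$ for $i\ge1$ and
$$CD^{2u-c-c'}\sum_{i\ge1}\Phi(A_i)\le\tfrac12\Phi(A).$$
Induction on $|A|$ in (13) now gives $E(A)\le2C_D\Phi(A)$. ∎

### 6.5. Choice of the map

First take $W'=W$, $u=m$, and any tame injection $\psi:W\to\mathbb R^m$. Lemmas 9 and 10 settle two cases.

- If $P^-$ and $Q^-$ are both nonconstant, take $c=c'=2$. This suffices because $m\le2d$.
- If exactly one of them is nonconstant and $m\le3d/2$, we can take $c+c'=3$, which again suffices.

In the remaining cases we may assume, after inversion if necessary, that $P_a^-=\mathfrak h$ is constant and that **either $m>3d/2$ or $Q^-$ is also constant**.

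Let $N=\{g:\operatorname{Ad}(g)\mathfrak h=\mathfrak h\}$, and let $H$ be the identity component of $\bigcap_{g\in N}g\Sigma g^{-1}$. Then $H$ is a tame connected algebraic subgroup, it is normalized by $N$, and $XH=X$. By Lemma 7, its Lie algebra contains $\mathfrak h$.

We have $\mathfrak h\subset P_a$ and $\dim_{\mathbb R}\mathfrak h=2(m-e)$. So the maximal rank $u$ of the projection $W\to G/H$ satisfies, by (12),
$$u\le m-2(m-e)=2e-m\le\min(d,\,2d-m).\tag{14}$$
If $u=0$, then $W$ lies in one flat $aH\subset X$ and we are done. So assume $u\ge1$.

Let $W'$ be the tame open subset of $W$ on which the rank equals $u$. Its complement is a proper analytic subset of $W$, so it has dimension less than $m$. The sets $W'\cap aH$, for $a\in W'$, are manifolds of dimension $m-u$. A tame set of representatives for them therefore has dimension $u$. By (S1), there is a tame map $\psi:W'\to\mathbb R^u$ whose nonempty fibres are exactly these sets.

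Suppose $Y_g\neq\emptyset$. Since $XH=X$, the set $W'\cap g^{-1}X$ is a union of fibres of $\psi$. By Lemma 9(a), its image has dimension at most $u-1$. Moreover, $aH$ determines $gaH$, so $\psi(ga)$ is a semialgebraic function of $\psi(a)$ where both are defined. Hence we can take $c=1$ in Lemma 10.

If $m>3d/2$, then $u<d/2$ by (14). Lemma 10 applies with $c=1$ and $c'=0$.

Finally, suppose $Q^-$ is constant, and let $Y'_g\neq\emptyset$. For $a\in Y'_g$ we have
$$\operatorname{Ad}(ag)\mathfrak h=Q^-_{ag}=Q^-_a=\operatorname{Ad}(a)\mathfrak h,$$
so $g\in N$. Therefore $Xg^{-1}H=XHg^{-1}=Xg^{-1}$, and $W'\cap Xg^{-1}$ is also a union of fibres of $\psi$. By Lemma 9(a), its image has dimension at most $u-1$. Since $u\le d$ by (14), Lemma 10 applies with $c=c'=1$.

This completes the induction and proves Theorem 3. ∎

## References

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

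[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GK] L. Guth, N. H. Katz, On the Erdős distinct distances problem in the plane, *Ann. of Math.* 181 (2015).

[Hu] X. Hu, Complexity-sensitive additive energy and off-diagonal Young inequalities on bounded-degree algebraic varieties, arXiv:2608.18956.

[IKLPS] A. Iosevich, D. Koh, S. Lee, T. Pham, C.-Y. Shen, On restriction estimates for the zero radius sphere over finite fields, *Canad. J. Math.* 73 (2021).

[JW] Y. Jing, S. Wu, Near diagonal additive energy bound for points on algebraic surfaces, arXiv:2608.14467.

[KS] D. Koh, C.-Y. Shen, Sharp extension theorems and Falconer distance problems for algebraic curves in two dimensional vector spaces over finite fields, *Rev. Mat. Iberoam.* 28 (2012).

[Le] M. Lewko, A Szemerédi–Trotter theorem in arbitrary fields, arXiv:2609.27023.

[LL] A. Lewko, M. Lewko, Endpoint restriction estimates for the paraboloid over finite fields, *Proc. Amer. Math. Soc.* 140 (2012).

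[LR] G. Lachaud, R. Rolland, On the number of points of algebraic sets over finite fields, *J. Pure Appl. Algebra* 219 (2015).

[MST] A. Milojević, B. Sudakov, I. Tomon, Point-variety incidences, unit distances and Zarankiewicz's problem for algebraic graphs, arXiv:2403.08756.

[MT] G. Mockenhaupt, T. Tao, Restriction and Kakeya phenomena for finite fields, *Duke Math. J.* 121 (2004).

[PX] T. Pham, B. Xue, Sharp spherical $L^p\to L^4$ extension estimates over finite fields in odd dimensions, arXiv:2610.29664.

[Sh] I. D. Shkredov, On multiplicative energy of subsets of varieties, *Canad. J. Math.*, published online 2022; arXiv:2101.09770.

[SSZ] A. Sheffer, E. Szabó, J. Zahl, Point-curve incidences in the complex plane, *Combinatorica* 38 (2018).

[ST] J. Solymosi, T. Tao, An incidence theorem in higher dimensions, *Discrete Comput. Geom.* 48 (2012).

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.
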